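\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{result}{Result}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\one}{\mathbf{1}}

\title{The Assignment Problem with Arbitrary Costs\\ in Sublinear Parallel Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the parallel complexity of minimum-cost perfect matching in bipartite graphs when the costs are arbitrary. For polynomially bounded costs, polylogarithmic-time algorithms have been known since the 1980s. For arbitrary costs, the best known time with polynomially many processors has remained linear in the number $n$ of vertices, up to logarithmic factors. We give a deterministic algorithm that runs in $\Ot(n^{8/9})$ time and accesses the costs only through additions, subtractions and comparisons. Its main component computes, in $\Ot(\delta^{-8})$ time, an exactly feasible dual solution whose tight edges match all but a $\delta$ fraction of the vertices.
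\end{abstract}

\section{Introduction}

Matching is a central problem in the theory of parallel algorithms. Karp, Upfal and Wigderson~\cite{KUW86} and Mulmuley, Vazirani and Vazirani~\cite{MVV87} showed that a minimum-cost perfect matching can be found in randomized NC if the costs are written in unary, and bipartite matching was recently placed in NC~\cite{CGGRT26}. The case of costs written in binary is a long-standing open problem~\cite{GHR95}. To our knowledge, even for bipartite graphs it was not known whether polynomially many processors can solve it in \emph{sublinear} time. In this paper we show that they can.

We first define the problem and the model, and then state our results and compare them with earlier work.

\paragraph{Problem Definition.} In the \emph{assignment problem} we are given a set $A$ of $n$ rows, a set $B$ of $n$ columns, and a cost $c_{uv}$ for every edge $uv\in A\times B$. The goal is to find a perfect matching of minimum total cost. Let $V:=A\cup B$. A vector of \emph{prices} $x=(x_v)_{v\in V}$ is \emph{feasible} if
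\[
x_v-x_u\le c_{uv}\qquad\text{for all }u\in A,\ v\in B,
\]
and an edge is \emph{tight} if its constraint holds with equality. The \emph{deficiency} $\dfc(x)$ of a feasible vector is $n$ minus the size of a maximum matching of tight edges. A matching of tight edges has minimum cost among all matchings that cover the same vertices. In particular, a perfect matching of tight edges is an optimal assignment.

\paragraph{Computational Model.} We use a CRCW PRAM with $\poly(n)$ processors, and ``time'' always means parallel time. Costs, and numbers derived from them, can be added, subtracted and compared in one step. All other computation is on ordinary $O(\log n)$-bit words.

If the costs are $\ell$-bit integers, then the numbers that we derive from them are integers of $\ell+O(\log n)$ bits. Our bounds therefore also hold at the level of bit operations, with $\poly(n,\ell)$ processors and an extra factor polylogarithmic in $n\ell$ in the time.

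\subsection{Our Contributions and Related Work}

Our main result is the following.

\begin{result}\label{res:exact}
The assignment problem with arbitrary real costs can be solved deterministically in $\Ot(n^{8/9})$ time with $\poly(n)$ processors.
\end{result}

Two approaches were available before. The Hungarian method~\cite{Kuhn55} performs $n$ shortest path computations one after another, and so takes $\Ot(n)$ time for any costs. Cost scaling~\cite{Gabow85,OS93} reduces an instance with $\ell$-bit costs to a sequence of $\Ot(\ell)$ instances with small costs. Together with~\cite{KUW86,MVV87}, this gives $\Ot(\min\{n,\ell\})$ time, which is no better than the Hungarian method once $\ell\ge n$.

Goldberg, Plotkin and Vaidya~\cite{GPV93} and Goldberg, Plotkin, Shmoys and Tardos~\cite{GPST92} gave deterministic algorithms that take sublinear time for small costs, but their times also grow linearly with $\ell$. More recent papers concentrate on reducing the total work, either for polynomially bounded costs~\cite{BGJV25} or for real costs~\cite{KNS25}. The parallel time in the latter is superlinear.

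We obtain Result~\ref{res:exact} from an approximation scheme for the deficiency.

\begin{result}\label{res:approx}
For arbitrary real costs and any $\delta\in[1/n,1]$, a feasible price vector of deficiency at most $\delta n$ can be computed deterministically in $\Ot(\delta^{-8})$ time with $\poly(n)$ processors.
\end{result}

When $1/\delta$ is polylogarithmic, this is an NC algorithm. Its guarantee is different from approximating the weight of a matching~\cite{HV06}, for which one can discard all but the leading bits of the weights. In Result~\ref{res:approx}, feasibility and tightness are exact, so every bit can matter.

We do not decide whether the exact problem is in NC, and we make no attempt to minimize the number of processors.

\paragraph{Further Related Work.} Our algorithm uses several known ideas. Representing a variable by its threshold events is standard in convex labeling problems~\cite{Hochbaum01,Ishikawa03}. On this representation we run a damped matrix scaling iteration, as used for unbalanced optimal transport~\cite{CPSV18}. Its analysis by level sets resembles that of proportional allocation~\cite{AZM18}. Our comparisons between optima are lattice arguments in the style of Topkis~\cite{Topkis78}. Discarding a constant fraction of the candidates by testing medians goes back to Megiddo~\cite{Megiddo84}. We also use approximate counting by rounded step functions~\cite{GKMSVV11} and the ball carving of Rozho\v{n} and Ghaffari~\cite{RG20}. For the related stable matching problem, Feder, Megiddo and Plotkin~\cite{FMP00} achieved a parallel time of roughly the square root of the input size.

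\section{Preliminaries}

\paragraph{Notations.} We assume $n\ge2$ and write $L:=\lceil\log_2(2n)\rceil$ and $C:=\max_{uv}|c_{uv}|$. The notation $\Ot(\cdot)$ hides powers of $\log n$. We set $\sigma_v:=1$ for $v\in A$ and $\sigma_v:=-1$ for $v\in B$. The indicator vector of $D\subseteq V$ is $\one_D$, and inequalities between vectors are coordinatewise. Negating all prices and exchanging $A$ with $B$ preserves feasibility and tightness. The words ``by symmetry'' refer to this operation.

\emph{Until Section~\ref{sec:finish}, all costs and prices are integers.} We use the following two tools.

\begin{proposition}[\cite{GPV93}]\label{prop:gpv}
A maximum matching of a bipartite graph with $O(n)$ vertices can be found deterministically in $\Ot(n^{2/3})$ time with $\poly(n)$ processors.
\end{proposition}

\begin{proposition}[\cite{RG20}]\label{prop:carve}
Let $G$ be a graph on $V$ and let $\eps\in(0,1)$. In $\Ot(1/\eps)$ time we can deterministically remove at most $2\eps n$ vertices so that every remaining component lies in a ball of $G$ of radius $O(L^3/\eps)$.
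\end{proposition}

\begin{proof}
We recall the procedure, since we need it for general $\eps$ and on a PRAM. Give the vertices distinct $L$-bit labels. We process the bits in order, maintaining that adjacent remaining vertices have labels that agree on all processed bits.

To process a bit, call a label blue if this bit is $0$ and red otherwise, and repeat the following step $R:=\lceil 2L\ln(2n)/\eps\rceil+1$ times. Each red vertex with a blue neighbor proposes to the label of one such neighbor. If a blue label receives more than $\eps/L$ proposals per current holder, it accepts, and the proposers adopt it. Otherwise it refuses, and the proposers are removed.

Each acceptance multiplies the number of holders by more than $1+\eps/L$, so every blue label refuses within $R$ steps. From then on its holders have no red neighbor. Adoption does not change the bits processed earlier, so the invariant holds. At most $(\eps/L)\cdot 2n$ vertices are removed per bit. In the end each component has a single label, and all holders of a label are within distance $LR$ in $G$ of its first holder.
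\end{proof}

\subsection{Boxes and Live Edges}

A \emph{box} $I$ is a product of intervals $I_v=[a_v,b_v]$, $v\in V$, with integer endpoints, that contains a feasible vector. We let $\dfc(I)$ be the smallest deficiency of a feasible vector in $I$.

\begin{fact}\label{fact:start}
The box $[-3C,3C]^V$ has deficiency $0$.
\end{fact}

\begin{proof}
By duality, some feasible integer vector has a tight perfect matching. Shift it so that one row has price $0$. Then all columns have price at most $C$, and the partner of this row has price at least $-C$. Hence all rows have price at least $-2C$. The two ends of a matched edge differ in price by at most $C$, which gives the remaining bounds.
\end{proof}

A box is \emph{normal} if both of its corners $a$ and $b$ are feasible. To \emph{normalize} a box, we replace $b_v$ by $\min\{b_v,\min_u(b_u+c_{uv})\}$ for each column $v$, and $a_u$ by $\max\{a_u,\max_v(a_v-c_{uv})\}$ for each row $u$. This gives a normal box with the same feasible vectors.

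An edge $uv\in A\times B$ is \emph{live} if $b_v-a_u>c_{uv}$, and \emph{dead} otherwise. The constraint of a dead edge holds throughout the box, and the edge stays dead when the box shrinks. The live edges form the \emph{live graph} on $V$. Components, balls and walks always refer to this graph.

\begin{fact}\label{fact:width}
In a normal box, both ends of a live edge have intervals of positive length.
\end{fact}

Indeed, $b_u\ge b_v-c_{uv}>a_u$ and $a_v\le a_u+c_{uv}<b_v$.

To \emph{freeze} a row $u$, we replace $I_u$ by $\{b_u\}$. To freeze a column $v$, we replace $I_v$ by $\{a_v\}$. Raising the price of a row, or lowering that of a column, preserves feasibility and destroys at most one edge of a tight matching. This gives the following.

\begin{fact}\label{fact:freeze}
Freezing a vertex of a normal box keeps the box normal, makes all edges at that vertex dead, and increases the deficiency by at most $1$.
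\end{fact}

\subsection{Perturbed Optima}

A \emph{perturbation} is a family $g=(g_v)_{v\in V}$ of convex piecewise linear functions on $\mathbb R$, each with at most one breakpoint, located at an integer. Its \emph{size} is the largest absolute value of a slope. For a number $\tau$, we write $g+\tau$ for the perturbation obtained by adding $\tau$ to \emph{all slopes}. A \emph{$g$-optimum} of a box $I$ is a minimizer of
\[
\sum_{v\in V}\big(\sigma_vx_v+g_v(x_v)\big)
\]
over the feasible vectors $x\in I$. For $g=0$, this is the dual of the assignment problem restricted to $I$. Every $g$-optimum $x$ satisfies
\begin{align}
\sum_{v\in D}\big(\sigma_v+g_v'(x_v-\half)\big)&\le0 &&\text{if $x-\one_D$ is feasible and lies in $I$,}\label{eq:down}\\
\sum_{v\in D}\big(\sigma_v+g_v'(x_v+\half)\big)&\ge0 &&\text{if $x+\one_D$ is feasible and lies in $I$.}\label{eq:up}
\end{align}
For $U\subseteq A$, let $\Gamma_x(U)$ be the set of columns joined to $U$ by an edge that is tight for $x$. Slacks are integers, so $x-\one_{U\cup\Gamma_x(U)}$ is feasible whenever $x$ is.

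\begin{lemma}\label{lem:stable}
If $g$ has size at most $\gamma\le1/2$, then every $g$-optimum $q$ of $I$ has $\dfc(q)\le\dfc(I)+4\gamma n$.
\end{lemma}

\begin{proof}
Let $x\in I$ attain $\dfc(I)$, and let $M$ be a maximum matching of $x$-tight edges. Put $P:=\{v:q_v>x_v\}$ and $P':=\{v:q_v<x_v\}$.

If $uv\in M$ and the column $v$ is in $P$, then $q_u\ge q_v-c_{uv}>x_v-c_{uv}=x_u$. Thus at most $|A\cap P|$ edges of $M$ meet $P$.

If $uv$ is $q$-tight and the row $u$ is in $P$, then $q_v=q_u+c_{uv}>x_u+c_{uv}\ge x_v$. Hence $\Gamma_q(U)\subseteq P$ for every $U\subseteq A\cap P$. Since $q_v>a_v$ on $P$, we can apply~\eqref{eq:down} to $U\cup\Gamma_q(U)$. It gives $(1-\gamma)|U|\le(1+\gamma)|\Gamma_q(U)|$, so $|\Gamma_q(U)|\ge|U|-2\gamma n$. By Hall's theorem, $P$ contains a $q$-tight matching with at least $|A\cap P|-2\gamma n$ edges.

We replace the edges of $M$ that meet $P$ by this matching, losing at most $2\gamma n$ edges. By symmetry we can do the same for $P'$. The edges of $M$ outside $P\cup P'$ are $q$-tight, and the lemma follows.
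\end{proof}

\begin{lemma}\label{lem:compare}
Let $q$ be a $g$-optimum and $p$ an $f$-optimum of the same box. Let $X$ be a component and $D:=\{v\in X:q_v>p_v\}$. Then
\[
\sum_{v\in D}g_v'(q_v-\half)\le\sum_{v\in D}f_v'(p_v+\half).
\]
\end{lemma}

\begin{proof}
Both $q-\one_D$ and $p+\one_D$ lie in the box. To see that they are feasible, we only need to check live edges $uv\in A\times B$ inside $X$. If $u\in D$ and $v\notin D$, then $q_v-q_u\le p_v-p_u-1\le c_{uv}-1$, so $q-\one_D$ is feasible. If $v\in D$ and $u\notin D$, then $p_v-p_u\le q_v-q_u-1\le c_{uv}-1$, so $p+\one_D$ is feasible. Now subtract~\eqref{eq:up} for $p$ from~\eqref{eq:down} for $q$.
\end{proof}

\section{Algorithms}

In this section we prove Results~\ref{res:exact} and~\ref{res:approx}. We first describe and analyze the algorithm assuming one subroutine, and then implement that subroutine.

\subsection{The Outline}

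We shrink a box until no edge is live, while keeping its deficiency small. The basic step, a \emph{zoom}, finds $32$ consecutive sub-boxes, any one of which can be kept at a small increase in deficiency. Its running time does not depend on the lengths of the intervals.

Zooming alone need not kill edges. The sub-boxes may be translates of one another, and then each zoom determines only a constant number of bits. To make faster progress, we view every walk from $u$ to $v$ as a prediction of $x_v-x_u$, namely the value this difference would have if all edges of the walk were tight. Inside a large ball, we use median predictions to choose a target price for each vertex, and we perturb the objective so that it pulls weakly towards the targets. We show that a constant fraction of the pairs in the ball then lose a constant fraction of their short walks.

There are only $n^{O(h)}$ walks with at most $h$ edges. So after $\Ot(h)$ repetitions, no ball of radius $h/2$ is large. At that point we can halve the size of the components by freezing an $\Ot(1/h)$ fraction of the vertices.

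\subsection{Zooms, Refinements and Medians}

The following subroutine is implemented in Section~\ref{sec:bracket}.

\begin{lemma}\label{lem:bracket}
Let $I$ be a box, let $g$ be a perturbation of size at most $1/4$, and let $1/\poly(n)\le\eta\le1/4$. In $\Ot(\eta^{-2})$ time we can compute an integer vector $z$ such that
\[
x^+\le z\le x^-
\]
for every $(g+\eta)$-optimum $x^+$ and every $(g-\eta)$-optimum $x^-$ of $I$.
\end{lemma}

We call $z$ a \emph{bracket} for $g$. It lies in $I$, but it need not be feasible. In the rest of this subsection, $\eta\le 2^{-12}$ is fixed.

\paragraph{Zooms.} Let $g$ have size at most $512\eta$. A \emph{zoom with $g$} computes a bracket $z^j$ for $g-2j\eta$, for each $j=0,\dots,32$. For $j=1,\dots,32$, let $q^j$ be a $(g-(2j-1)\eta)$-optimum of $I$; these vectors are used only in the analysis. By Lemma~\ref{lem:bracket},
\begin{equation}\label{eq:chain}
z^0\le q^1\le z^1\le q^2\le\dots\le q^{32}\le z^{32}.
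\end{equation}
We call $[z_v^{j-1},z_v^j]$ the $j$-th \emph{window} of $v$. The zoom selects an index $j(X)$ for each component $X$, replaces the interval of each $v\in X$ by its $j(X)$-th window, and normalizes.

\begin{lemma}\label{lem:zoom}
For any choice of the indices, a zoom produces a normal sub-box of $I$ with deficiency at most $\dfc(I)+O(\eta n)$.
\end{lemma}

\begin{proof}
Edges between different components are dead, so optimization over $I$ decomposes by components. Hence the vector that agrees with $q^{j(X)}$ on each $X$ is an optimum of $I$ for a perturbation of size at most $576\eta$. It lies in the selected windows by~\eqref{eq:chain}, and Lemma~\ref{lem:stable} bounds its deficiency.
\end{proof}

\paragraph{Refinements.} For $uv\in A\times B$, put $c(u\to v):=c_{uv}$ and $c(v\to u):=-c_{uv}$. The \emph{weight} $c(P)$ of a walk $P$ is the sum of these numbers over its steps.

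\begin{lemma}\label{lem:refine}
Using $O(\log n)$ zooms with $g=0$, we can turn a normal box $I$ into a normal sub-box $I'$ with the following property. For every edge that is live in $I'$, and for both orderings $(p,q)$ of its ends,
\[
I'_q\subseteq I_p+c(p\to q).
\]
\end{lemma}

\begin{proof}
For each edge $uv\in A\times B$, create the two \emph{tests} $(v,a_u+c_{uv})$ and $(u,b_v-c_{uv})$, using the corners of $I$. A test $(p,t)$ is \emph{open} if $t$ is in the interior of the current interval of $p$. The windows of a vertex have disjoint interiors. So in each zoom some index, used for all components, leaves at most a $1/32$ fraction of the open tests open. We select such an index. After $O(\log n)$ zooms no test is open.

Let $a',b'$ be the corners of $I'$, and let $uv\in A\times B$ be live in $I'$. Then $b'_v>a'_u+c_{uv}\ge a_u+c_{uv}$. Since the first test is not open, $a'_v\ge a_u+c_{uv}$. Since $I$ is normal, $b'_v\le b_v\le b_u+c_{uv}$. Thus $I'_v\subseteq I_u+c_{uv}$. By symmetry, the second test gives $I'_u\subseteq I_v-c_{uv}$.
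\end{proof}

We call one application of Lemma~\ref{lem:refine} a \emph{refinement}.

\paragraph{Medians.} Fix an integer $h\le\poly(n)$. A walk is \emph{short} if it has at least $1$ and at most $h$ edges. It may repeat vertices and edges.

\begin{lemma}\label{lem:median}
In $\Ot(h)$ time we can compute an integer $\mu_{uv}$, for every ordered pair $(u,v)\in V^2$ joined by a short walk, with the following property. At least a third of the short walks from $u$ to $v$ have weight at most $\mu_{uv}$, and at least a third have weight at least $\mu_{uv}$.
\end{lemma}

\begin{proof}
Let $F_j^{uv}(t)$ count the walks from $u$ to $v$ with $j$ edges and weight at most $t$. Then
\[
F_j^{uv}(t)=\sum_{p}F_{j-1}^{up}\big(t-c(p\to v)\big),
\]
where $p$ ranges over the live neighbors of $v$. We evaluate this recurrence for $j=1,\dots,h$, and after each step we round all values down to $\lceil\log_2(10h)\rceil+1$ significant bits. The values are at most $n^h$, so each rounded function is a nondecreasing step function with $O(h^2\log n)$ steps. One step of the recurrence takes $\Ot(1)$ time, by sorting the shifted breakpoints and adding the values.

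Fix $u,v$. Let $F:=\sum_{j=1}^hF_j^{uv}$, and let $\widetilde F$ be the corresponding sum of rounded functions. Each rounding keeps at least a $1-1/(10h)$ fraction of the value, so $0.9F\le\widetilde F\le F$. Let $\mu_{uv}$ be the least $t$ with $\widetilde F(t)\ge\widetilde F(\infty)/2$. Then $F(\mu_{uv})\ge0.45F(\infty)$ and $F(\mu_{uv}-1)\le0.56F(\infty)$.
\end{proof}

\subsection{The Main Algorithm}

Let $\delta\in[1/n,1]$ and let $C_0$ be a sufficiently large constant. We set
\[
\eps:=\frac{\delta}{4L},\qquad \rho:=\Big\lceil\frac{C_0L^4}{\delta}\Big\rceil,\qquad h:=2\rho,\qquad \eta:=h^{-3},\qquad \alpha:=2^{-10}.
\]
In particular, $\rho$ is at least the radius in Proposition~\ref{prop:carve}, and $\eta\le2^{-12}$.

\paragraph{Targets.} Let $S$ be a ball of radius $\rho$ with at least two vertices. Any two vertices of $S$, equal or not, are joined by a short walk. For $(r,u,v)\in S^3$ define
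\[
\Delta(r,u,v):=\mu_{ru}+\mu_{uv}-\mu_{rv}.
\]
Let $w$ be the smallest value taken by $|\Delta|$ such that at most an $\alpha$ fraction of the triples have $|\Delta|>w$. For uniformly random triples we then have
\begin{equation}\label{eq:quantile}
\Pr\big[|\Delta|>w\big]\le\alpha\le\Pr\big[|\Delta|\ge w\big].
\end{equation}
By averaging, we can choose a \emph{root} $r\in S$ with
\begin{equation}\label{eq:root}
\Pr_{u,v\in S}\big[|\Delta(r,u,v)|>w\big]\le\alpha.
\end{equation}
Let $\bar z$ be a bracket for the zero perturbation, and let $t$ be an integer median of the numbers $\bar z_v-\mu_{rv}$, $v\in S$. The \emph{target} of $v\in S$ is
\[
\pi_v:=t+\mu_{rv}.
\]
Thus $\bar z_v\le\pi_v$ for at least half of $S$, and $\bar z_v\ge\pi_v$ for at least half of $S$. We call a window of $v$ \emph{undecided} if it has positive length and contains $\pi_v$.

\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}
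\textbf{Algorithm 1.} \emph{Input:} the costs and $\delta$. \emph{Output:} a feasible price vector.
\begin{enumerate}
\item Let $I$ be the normalization of $[-3C,3C]^V$.
\item For $N=2^L,2^{L-1},\dots,2$, perform the following \emph{phase}.
\begin{enumerate}
\item While some ball of radius $\rho$ has more than $N/2$ vertices, perform a \emph{stage}:
\begin{enumerate}
\item In each component that contains such a ball, choose one, $S$, and compute its targets. Put $g_v(x):=512\eta\,|x-\pi_v|$ for $v$ in a chosen ball, and $g_v:=0$ otherwise.
\item Zoom with $g$. In a component with a chosen ball $S$, select the index for which the fewest vertices of $S$ have an undecided window. In other components select any index.
\item Perform $4h$ refinements.
\end{enumerate}
\item Apply Proposition~\ref{prop:carve} to the live graph, and freeze the removed vertices.
\end{enumerate}
\item Return the vector that equals $a$ on $A$ and $b$ on $B$.
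\end{enumerate}
\end{minipage}}
\medskip

Throughout the phase with parameter $N$, every component has at most $N$ vertices. This is clear for the first phase. After step~2(b), each component is a single frozen vertex or lies in a set that was a ball of radius $\rho$ when the loop ended. In both cases it has at most $N/2$ vertices.

We now analyze one stage. Fix a chosen ball $S$ and its component $X$, so that $|X|<2|S|$. Let $I^0$ be the box after the zoom with $g$, and let $I^i$ be the box after the $i$-th refinement. Call $v\in S$ \emph{low} if $I_v^0\subseteq(-\infty,\pi_v]$, and \emph{high} if $I_v^0\subseteq[\pi_v,\infty)$. A vertex can be both.

\begin{claim}\label{clm:balance}
At least $|S|/16$ vertices are low, and at least $|S|/16$ are high.
\end{claim}

\begin{proof}
Let $j$ be the selected index. Put $q:=q^j$ and $\tau:=-(2j-1)\eta$, so that $q$ is a $(g+\tau)$-optimum of the box at the start of the stage. Let $x^+$ and $x^-$ be optima of this box for the perturbations with all slopes $\eta$ and with all slopes $-\eta$, respectively. Then $x^+\le\bar z\le x^-$.

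Suppose that fewer than $|S|/8$ vertices of $S$ have $q_v\le\pi_v$. Then more than $3|S|/8$ have $\bar z_v\le\pi_v<q_v$, and these all belong to $D:=\{v\in X:q_v>x_v^+\}$. Therefore
\[
\sum_{v\in D}g_v'(q_v-\half)>512\eta\Big(\frac38-\frac18\Big)|S|=128\eta|S|.
\]
By Lemma~\ref{lem:compare}, this sum is at most $(\eta-\tau)|D|\le64\eta|X|<128\eta|S|$, a contradiction.

Suppose next that fewer than $|S|/8$ vertices of $S$ have $q_v\ge\pi_v$. The same count, with $D:=\{v\in X:x_v^->q_v\}$, gives $\sum_{v\in D}g_v'(q_v+\half)<-128\eta|S|$. By Lemma~\ref{lem:compare}, this sum is at least $-(\eta+\tau)|D|\ge0$, again a contradiction.

Each vertex has at most two undecided windows among its $32$. So at most $|S|/16$ vertices of $S$ have an undecided $j$-th window. The $j$-th window of any other vertex $v\in S$ contains $q_v$, and it either equals $\{q_v\}$ or avoids $\pi_v$. Such a vertex is low if $q_v\le\pi_v$ and high if $q_v\ge\pi_v$. The claim follows.
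\end{proof}

We say that a pair $(u,v)\in S^2$ \emph{survives} if more than two thirds of the short walks from $u$ to $v$ at the start of the stage are still live at its end.

\begin{claim}\label{clm:transfer}
If $(u,v)$ survives, then $I_v^{4h}$ has positive length, and
\[
I_v^{i+h}\subseteq I_u^i+\mu_{uv}\qquad\text{for all }0\le i\le3h.
\]
\end{claim}

\begin{proof}
The first statement follows from Fact~\ref{fact:width}. Let $P$ be a walk from $u$ to $v$ with $k\le h$ edges that is live at the end of the stage. It is live throughout the stage, so $k$ applications of Lemma~\ref{lem:refine} give $I_v^{i+h}\subseteq I_v^{i+k}\subseteq I_u^i+c(P)$. By Lemma~\ref{lem:median}, there are two such walks $P,P'$ with $c(P)\le\mu_{uv}\le c(P')$. The intersection of $I_u^i+c(P)$ and $I_u^i+c(P')$ is contained in $I_u^i+\mu_{uv}$.
\end{proof}

The next lemma is the main step of the analysis. It holds whatever the magnitude of $w$, which is why the number of stages does not depend on the costs.

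\begin{lemma}\label{lem:progress}
At least an $\alpha^2/2$ fraction of the pairs in $S^2$ do not survive.
\end{lemma}

\begin{proof}
Suppose otherwise. Call $v\in S$ \emph{good} if at most an $\alpha/2$ fraction of the pairs $(v,\cdot)$ fail to survive. By Markov's inequality, at most an $\alpha$ fraction of the vertices are not good.

We first find a good vertex with a short interval. By Claim~\ref{clm:balance}, at least a $2^{-8}=4\alpha$ fraction of the pairs $(u,v)$ have $u$ low and $v$ high. Discard the pairs with $|\Delta(r,u,v)|>w$, those in which $v$ is not good, and those that do not survive. By~\eqref{eq:root}, this discards less than a $3\alpha$ fraction of $S^2$, so some pair $(u,v)$ remains. By Claim~\ref{clm:transfer},
\[
I_v^h\subseteq I_v^0\cap(I_u^0+\mu_{uv})\subseteq[\pi_v,\ \pi_u+\mu_{uv}].
\]
Hence $I_v^h$ has length at most $\pi_u+\mu_{uv}-\pi_v=\Delta(r,u,v)\le w$.

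Now choose $(r',u',v')\in S^3$ uniformly at random. By~\eqref{eq:quantile}, with probability at least $\alpha-\alpha/2-3\alpha^2/2>0$, we have $|\Delta(r',u',v')|\ge w$ and the four pairs $(v,r')$, $(r',u')$, $(u',v')$, $(r',v')$ all survive. Fix such a triple.

Claim~\ref{clm:transfer} for $(v,r')$ shows that $J:=I_{r'}^{2h}$ has length at most $w$. For the other three pairs it gives
\[
I_{v'}^{4h}\subseteq(J+\mu_{r'u'}+\mu_{u'v'})\cap(J+\mu_{r'v'}).
\]
These two translates of $J$ are offset by at least $w$, so they share at most one point. But $I_{v'}^{4h}$ has positive length, a contradiction.
\end{proof}

\begin{lemma}\label{lem:stages}
Each phase has $O(h\log n)$ stages.
\end{lemma}

\begin{proof}
Let $X_0$ be a component at the start of the phase. Let $\nu_{uv}$ be the current number of short walks from $u$ to $v$, and put
\[
\Phi:=\sum_{u,v\in X_0}\ln(1+\nu_{uv}).
\]
Then $0\le\Phi\le N^2\ln(1+hn^h)$, and $\Phi$ never increases. A pair that does not survive has $\nu_{uv}\ge1$ before the stage and loses at least a third of its walks. Its term therefore drops by at least $\ln(6/5)$.

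By Lemma~\ref{lem:progress}, a stage that chooses a ball in $X_0$ decreases $\Phi$ by $\Omega(N^2)$. So there are $O(h\log n)$ such stages. Balls only shrink, so these stages form an initial segment of the phase. As this holds for every $X_0$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:approx}
For integer costs and $\delta\in[1/n,1]$, Algorithm~1 runs in $\Ot(\delta^{-8})$ time and returns a feasible vector of deficiency at most $\delta n$.
\end{theorem}

\begin{proof}
There are $L$ phases, $O(h\log n)$ stages per phase, and $O(h\log n)$ zooms per stage. This makes $O(h^2L^3)$ zooms in total, each taking $\Ot(\eta^{-2})=\Ot(h^6)$ time. The remaining work in a stage consists of one more bracket, the medians, and searches over balls and triples, and takes $\Ot(h^6)$ time. Step~2(b) takes $\Ot(1/\delta)$ time. The total is $\Ot(h^8)=\Ot(\delta^{-8})$.

The deficiency of the box starts at $0$ by Fact~\ref{fact:start}. By Lemma~\ref{lem:zoom}, the zooms add $O(h^2L^3\eta n)=O(L^3n/h)$ to it, which is at most $\delta n/2$ for large $C_0$. By Fact~\ref{fact:freeze}, freezing adds at most $L\cdot2\eps n=\delta n/2$.

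After the last phase every component is a single vertex, so every vector in the box is feasible. The returned vector is thus an optimum for the zero perturbation. By Lemma~\ref{lem:stable}, its deficiency is at most $\dfc(I)\le\delta n$.
\end{proof}

\subsection{Implementation of the Brackets}\label{sec:bracket}

We now prove Lemma~\ref{lem:bracket}. For every vertex $v$ we construct a nondecreasing function $y_v(t)$ whose sign indicates whether $t$ is below or above the price of $v$. A bounded monotone function is well approximated by a step function with few steps, however long its domain is. This lets us treat all thresholds $t$ at once.

\paragraph{The Fixed Point.} Set
\[
\theta:=\frac{\eta}{10\ln(2n)},\qquad \Lambda:=\Big\lceil\frac1\theta\ln\frac{100n^2}{\eta}\Big\rceil,\qquad \kappa:=\frac{\eta}{40\Lambda},\qquad E:=e^{-\theta\Lambda}.
\]
Then $\theta\le\eta/10$, $E\le\eta/(100n^2)$ and $1/\kappa=\Ot(\eta^{-2})$.

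For $t\in\mathbb Z+\half$ let $s_v(t):=1+\sigma_vg_v'(t)$, and extend $s_v$ to $\mathbb R$ by linear interpolation. It takes values in $[3/4,5/4]$. It is nondecreasing for rows and nonincreasing for columns. With $\clip(t):=\max\{-1,\min\{1,t\}\}$, define
\[
\mathrm{lo}_v(t):=\Lambda\clip\big(2(t-b_v)\big),\qquad \mathrm{hi}_v(t):=\Lambda\clip\big(2(t-a_v)\big).
\]
Given continuous nondecreasing functions $y_v:\mathbb R\to[-\Lambda,\Lambda]$, put
\begin{align*}
Y_u(t)&:=\ln s_u(t)-\ln\sum_{v\in B}e^{-y_v(t+c_{uv})}&&(u\in A),\\
Y_v(t)&:=\ln\sum_{u\in A}e^{y_u(t-c_{uv})}-\ln s_v(t)&&(v\in B),\\
(\mathcal Ty)_v(t)&:=\max\big\{\mathrm{lo}_v(t),\ \min\{\mathrm{hi}_v(t),\ (1-\kappa)Y_v(t)\}\big\}&&(v\in V).
\end{align*}
The functions $(\mathcal Ty)_v$ are again continuous and nondecreasing, with values in $[-\Lambda,\Lambda]$. The logarithm of a sum of exponentials is $1$-Lipschitz in the supremum norm, so $\mathcal T$ is a contraction with factor $1-\kappa$. From now on, $y$ denotes its unique fixed point. Note that $y_v(t)=-\Lambda$ for $t\le a_v-\half$.

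Define the \emph{loads}
\[
D_u(t):=\sum_{v\in B}e^{y_u(t)-y_v(t+c_{uv})}\quad(u\in A),\qquad
D_v(t):=\sum_{u\in A}e^{y_u(t-c_{uv})-y_v(t)}\quad(v\in B).
\]

\begin{claim}\label{clm:load}
Suppose $t\le b_v-\half$ and $y_v(t)>-\Lambda$. Then $D_v(t)\le e^{\eta/20}s_v(t)$ if $v$ is a row, and $D_v(t)\ge e^{-\eta/20}s_v(t)$ if $v$ is a column.
\end{claim}

\begin{proof}
Here $\mathrm{lo}_v(t)=-\Lambda<y_v(t)$, so $y_v(t)\le(1-\kappa)Y_v(t)$. This gives $Y_v(t)\ge y_v(t)-2\kappa\Lambda=y_v(t)-\eta/20$. It remains to note that $D_v=s_ve^{y_v-Y_v}$ for a row and $D_v=s_ve^{Y_v-y_v}$ for a column.
\end{proof}

\paragraph{Comparison with an Optimum.} Fix a $(g+\eta)$-optimum $x$, and write
\[
\lambda_v:=y_v(x_v-\half),\qquad \bar s_v:=s_v(x_v-\half).
\]
We will show that $\lambda_v<-1$ for all $v$. For $Z\in\{A,B\}$ define
\[
H_Z(\xi):=\sum_{v\in Z:\ \lambda_v>\xi}\bar s_v,\qquad
Q_Z:=\int_{-\Lambda}^{\infty}H_Z(\xi)e^{\theta\xi}\,d\xi=\sum_{v\in Z}\bar s_v\int_{-\Lambda}^{\lambda_v}e^{\theta\xi}\,d\xi.
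\]
The optimality of $x$ bounds $Q_A$ in terms of $Q_B$, and its feasibility bounds $Q_B$ in terms of $Q_A$.

\begin{claim}\label{clm:QA}
$Q_A\le e^{-0.9\eta}Q_B+2nE$.
\end{claim}

\begin{proof}
Let $\xi\ge1-\Lambda$ and $U:=\{u\in A:\lambda_u>\xi\}$. If $u\in U$ and $uv$ is tight, then $e^{\lambda_u-\lambda_v}$ is one of the terms of $D_u(x_u-\half)$. By Claim~\ref{clm:load} it is at most $\frac54e^{\eta/20}\le e$, so $\lambda_v>\xi-1$.

Thus every $v\in U\cup\Gamma_x(U)$ has $\lambda_v>-\Lambda$, and hence $x_v>a_v$. Applying~\eqref{eq:down} to this set gives
\[
\sum_{u\in U}(\bar s_u+\eta)\le\sum_{v\in\Gamma_x(U)}(\bar s_v-\eta).
\]
All $\bar s_v$ are at most $5/4$, and $(1+0.8\eta)/(1-0.8\eta)\ge e^\eta$. Hence $H_A(\xi)\le e^{-\eta}H_B(\xi-1)$.

Integrating against $e^{\theta\xi}$, the range $\xi\ge1-\Lambda$ contributes at most $e^{\theta-\eta}Q_B$ to $Q_A$. The range $-\Lambda\le\xi\le1-\Lambda$ contributes at most $\frac54ne^\theta E\le2nE$.
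\end{proof}

\begin{claim}\label{clm:QB}
$Q_B\le e^{0.4\eta}Q_A+2n^2E$.
\end{claim}

\begin{proof}
All integrals below are Stieltjes integrals with respect to continuous monotone functions, for which the usual chain rule holds. Fix an edge $uv\in A\times B$ and put
\[
\varphi(t):=y_u(t),\qquad \psi(t):=y_v(t+c_{uv}),\qquad f:=e^{\varphi-\psi},\qquad F:=e^{\varphi-(1-\theta)\psi}.
\]
Then $F=fe^{\theta\psi}=f^{1-\theta}e^{\theta\varphi}$ and $dF=F\,d\varphi-(1-\theta)F\,d\psi$. Also $F>0$, and $F=E$ for all sufficiently small $t$. We integrate up to $t=x_v-c_{uv}-\half$, which is at most $x_u-\half$ because $x$ is feasible. This gives
\begin{equation}\label{eq:edge}
(1-\theta)\int_{-\infty}^{x_v-c_{uv}-1/2}fe^{\theta\psi}\,d\psi\ \le\ \int_{-\infty}^{x_u-1/2}f^{1-\theta}e^{\theta\varphi}\,d\varphi+E.
\end{equation}
We will sum~\eqref{eq:edge} over all edges. For each vertex $v$, the half-line on which $y_v=-\Lambda$ has $dy_v$-measure zero. So Claim~\ref{clm:load} applies in the integrals that follow.

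For a fixed column $v$, the integrals on the left add up to
\[
\int_{-\infty}^{x_v-1/2}D_v\,e^{\theta y_v}\,dy_v\ \ge\ e^{-\eta/20}\,\bar s_v\int_{-\Lambda}^{\lambda_v}e^{\theta\xi}\,d\xi,
\]
because $s_v$ is nonincreasing.

For a fixed row $u$, concavity shows that the $n$ functions $f^{1-\theta}$ add up to at most $n^\theta D_u^{1-\theta}$. Since $s_u$ is nondecreasing, on the range of integration this is at most
\[
n^\theta\big(e^{\eta/20}\bar s_u\big)^{1-\theta}\le(2n)^\theta e^{\eta/20}\bar s_u=e^{3\eta/20}\bar s_u.
\]
So the integrals on the right add up to at most $e^{3\eta/20}\bar s_u\int_{-\Lambda}^{\lambda_u}e^{\theta\xi}d\xi$.

Altogether, $(1-\theta)e^{-\eta/20}Q_B\le e^{3\eta/20}Q_A+n^2E$. The claim follows because $1/(1-\theta)\le e^{\eta/5}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bracket}]
Claims~\ref{clm:QA} and~\ref{clm:QB} give $Q_B\le e^{-\eta/2}Q_B+4n^2E$. Since $1-e^{-\eta/2}\ge\eta/3$, we get $Q_B\le0.12$, and then $Q_A\le0.13$. A single vertex with $\lambda_v\ge-1$ would contribute at least $\frac34\int_{-2}^{-1}e^{\theta\xi}d\xi>\frac12$ to one of these sums. So there is no such vertex. Together with the symmetric statement, in which $y_v(t)$ becomes $-y_v(-t)$, we obtain
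\begin{equation}\label{eq:signs}
y_v(x_v^+-\half)<-1\qquad\text{and}\qquad y_v(x_v^-+\half)>1
\end{equation}
for all $v$, all $(g+\eta)$-optima $x^+$ and all $(g-\eta)$-optima $x^-$.

It remains to approximate $y$ on $\mathbb Z+\half$. The costs are integers, so the values of $\mathcal Ty$ on this set depend only on the values of $y$ on this set. We store each function as a step function, given by a sorted list of integer breakpoints and the values between them. On $\mathbb Z+\half$, each of $s_v$, $\mathrm{lo}_v$ and $\mathrm{hi}_v$ has at most one breakpoint.

Start from the zero functions and repeatedly apply $\mathcal T$, as follows. For each vertex, sort the shifted breakpoints of the $n$ functions on the other side together with those of $s_v$, $\mathrm{lo}_v$ and $\mathrm{hi}_v$. Evaluate the formula on each resulting piece with additive error at most $\kappa/2$, rounding to a fixed grid of spacing $\Theta(\kappa)$. Take prefix maxima to restore monotonicity; this does not increase the error, since the exact result is monotone. Finally, merge adjacent pieces with equal values.

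Each function then has $O(\Lambda/\kappa)=\poly(n)$ steps, and its values have $O(\log n)$ bits. So one iteration takes $\Ot(1)$ time with $\poly(n)$ processors. Breakpoints are only shifted by costs and compared.

After $T:=\lceil\kappa^{-1}\ln(2\Lambda)\rceil=\Ot(\eta^{-2})$ iterations, the computed functions $\widetilde y_v$ differ from $y_v$ by at most $(1-\kappa)^T\Lambda+\half\le1$. By~\eqref{eq:signs}, $\widetilde y_v(x_v^+-\half)<0<\widetilde y_v(x_v^-+\half)$. We output as $z_v$ the breakpoint at which $\widetilde y_v$ first becomes nonnegative. It satisfies $x_v^+\le z_v\le x_v^-$.
\end{proof}

\subsection{Exact Assignments and Real Costs}\label{sec:finish}

The following theorem formalizes Results~\ref{res:exact} and~\ref{res:approx}.

\begin{theorem}\label{thm:exact}
For arbitrary real costs, an optimal assignment, together with feasible prices for which it is tight, can be computed deterministically in $\Ot(n^{8/9})$ time with $\poly(n)$ processors. Theorem~\ref{thm:approx} also holds for real costs.
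\end{theorem}

\begin{proof}
First let the costs be integers. Theorem~\ref{thm:approx} with $\delta=n^{-1/9}$ gives, in $\Ot(n^{8/9})$ time, a feasible $x$ with $\dfc(x)\le n^{8/9}$. We find a maximum matching $M$ of tight edges by Proposition~\ref{prop:gpv}, and complete it with at most $n^{8/9}$ steps of the Hungarian method.

One step is as follows. Form the digraph with an arc $u\to v$ of length $c_{uv}+x_u-x_v\ge0$ for each $uv\in A\times B$, and an arc $v\to u$ of length $0$ for each $uv\in M$. By repeated min-plus squaring, compute in $\Ot(1)$ time the distances $d$ from the set of unmatched rows, and a simple shortest path to an unmatched column. The vector $x+d$ is feasible, and the edges of $M$ and of this path are tight for it. Replace $x$ by $x+d$ and augment $M$ along the path. Unmatched rows keep their prices, so all prices remain $O(nC)$ in absolute value.

Now let the costs be real. Every interval endpoint, breakpoint, median, target and price is obtained from the costs by additions, subtractions and comparisons. We may let the algorithm end by comparing $x_v-x_u$ with $c_{uv}$ for every edge. Run it for as many steps as the bound for integer costs allows. The outcomes of its comparisons form a finite system of homogeneous linear equations and strict inequalities in the costs, with integer coefficients. This system has a real solution, hence a rational one, hence an integer one. The algorithm behaves identically on that integer input. So it halts, its prices are feasible, and it has the same tight edges and matching. The same argument applies to Algorithm~1 alone.
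\end{proof}

\section{Examples and Applications}

We give three consequences of Theorem~\ref{thm:exact}. Each follows from a standard reduction to the assignment problem. In these reductions, a forbidden pair receives a cost large enough that an optimal assignment avoids it whenever possible.

\subsection{Weighted and Lexicographic Matchings}

To find a maximum-weight matching, add vertices to make the two sides equally large, negate the positive weights, and give all other pairs cost $0$. To find the lexicographically first perfect matching for an edge order $e_1,\dots,e_m$, give $e_i$ the cost $-2^{m-i}$. These costs have $m$ bits, so cost scaling gives no sublinear bound for them.

\begin{theorem}
In a bipartite graph with $n$ vertices, a maximum-weight matching for arbitrary real weights can be found deterministically in $\Ot(n^{8/9})$ time with $\poly(n)$ processors. The same holds for the lexicographically first perfect matching, if a perfect matching exists.
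\end{theorem}

\subsection{Minimum-Cost Flow with Unit Capacities}

Consider a digraph with $m$ arcs of capacity $1$ and no isolated vertices. Each vertex $p$ must have an integer net outflow $\beta_p$, where $\sum_p\beta_p=0$. Create one row for each arc and $\deg^+(p)-\beta_p$ columns for each vertex $p$; if one of these numbers is negative, there is no feasible flow. The row of an arc $(p,q)$ may be assigned to a column of $p$ at cost $0$, or to a column of $q$ at the cost of the arc. The second choice means that the arc carries flow.

A vertex $p$ then receives $\deg^+(p)$ rows minus its net outflow. So the assignments of this $m\times m$ instance that use only allowed pairs describe exactly the feasible integral flows, with the same costs.

\begin{theorem}
A minimum-cost flow in a network with $m$ unit-capacity arcs, integer supplies and arbitrary real costs can be found deterministically in $\Ot(m^{8/9})$ time with $\poly(m)$ processors.
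\end{theorem}

\begin{thebibliography}{99}

\bibitem{AZM18}
S.~Agrawal, M.~Zadimoghaddam, and V.~Mirrokni.
Proportional allocation: Simple, distributed, and diverse matching with high entropy.
In \emph{ICML}, 2018.

\bibitem{BGJV25}
J.~van den Brand, H.~Gholizadeh, Y.~Jiang, and T.~de Vos.
Parallel minimum cost flow in near-linear work and square root depth for dense instances.
arXiv:2503.13274, 2025.

\bibitem{CGGRT26}
A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, and T.~Thierauf.
Bipartite matching is in NC.
Preprint, 2026. See also S.~Kopparty and S.~Saraf, arXiv:2607.15554.

\bibitem{CPSV18}
L.~Chizat, G.~Peyr\'e, B.~Schmitzer, and F.-X.~Vialard.
Scaling algorithms for unbalanced optimal transport problems.
\emph{Math. Comp.}, 87, 2018.

\bibitem{FMP00}
T.~Feder, N.~Megiddo, and S.~A. Plotkin.
A sublinear parallel algorithm for stable matching.
\emph{Theor. Comput. Sci.}, 233, 2000.

\bibitem{Gabow85}
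H.~N. Gabow.
Scaling algorithms for network problems.
\emph{J. Comput. Syst. Sci.}, 31, 1985.

\bibitem{GPST92}
A.~V. Goldberg, S.~A. Plotkin, D.~B. Shmoys, and \'E.~Tardos.
Using interior-point methods for fast parallel algorithms for bipartite matching and related problems.
\emph{SIAM J. Comput.}, 21, 1992.

\bibitem{GPV93}
A.~V. Goldberg, S.~A. Plotkin, and P.~M. Vaidya.
Sublinear-time parallel algorithms for matching and related problems.
\emph{J. Algorithms}, 14, 1993.

\bibitem{GKMSVV11}
P.~Gopalan, A.~Klivans, R.~Meka, D.~\v{S}tefankovi\v{c}, S.~Vempala, and E.~Vigoda.
An FPTAS for \#Knapsack and related counting problems.
In \emph{FOCS}, 2011.

\bibitem{GHR95}
R.~Greenlaw, H.~J. Hoover, and W.~L. Ruzzo.
\emph{Limits to Parallel Computation: P-Completeness Theory}.
Oxford University Press, 1995.

\bibitem{Hochbaum01}
D.~S. Hochbaum.
An efficient algorithm for image segmentation, Markov random fields and related problems.
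\emph{J. ACM}, 48, 2001.

\bibitem{HV06}
S.~Hougardy and D.~E. Vinkemeier.
Approximating weighted matchings in parallel.
\emph{Inf. Process. Lett.}, 99, 2006.

\bibitem{Ishikawa03}
H.~Ishikawa.
Exact optimization for Markov random fields with convex priors.
\emph{IEEE Trans. Pattern Anal. Mach. Intell.}, 25, 2003.

\bibitem{KNS25}
A.~Karczmarz, W.~Nadara, and M.~Soko{\l}owski.
Strongly polynomial parallel work-depth tradeoffs for directed SSSP.
arXiv:2510.19780, 2025.

\bibitem{KUW86}
R.~M. Karp, E.~Upfal, and A.~Wigderson.
Constructing a perfect matching is in Random NC.
\emph{Combinatorica}, 6, 1986.

\bibitem{Kuhn55}
H.~W. Kuhn.
The Hungarian method for the assignment problem.
\emph{Naval Res. Logist. Quart.}, 2, 1955.

\bibitem{Megiddo84}
N.~Megiddo.
Linear programming in linear time when the dimension is fixed.
\emph{J. ACM}, 31, 1984.

\bibitem{MVV87}
K.~Mulmuley, U.~V. Vazirani, and V.~V. Vazirani.
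Matching is as easy as matrix inversion.
\emph{Combinatorica}, 7, 1987.

\bibitem{OS93}
J.~B. Orlin and C.~Stein.
Parallel algorithms for the assignment and minimum-cost flow problems.
\emph{Oper. Res. Lett.}, 14, 1993.

\bibitem{RG20}
V.~Rozho\v{n} and M.~Ghaffari.
Polylogarithmic-time deterministic network decomposition and distributed derandomization.
In \emph{STOC}, 2020.

\bibitem{Topkis78}
D.~M. Topkis.
Minimizing a submodular function on a lattice.
\emph{Oper. Res.}, 26, 1978.

\end{thebibliography}

\end{document}
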